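\documentclass[11pt, letterpaper]{article}
\title{Undecidability of Approximation Resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{times}
\usepackage{hyperref}

\DeclareMathOperator{\val}{{\sf val}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\gain}{{\sf gain}}
\DeclareMathOperator{\rej}{{\sf rej}}
\DeclareMathOperator{\off}{{\sf off}}
\DeclareMathOperator{\dfc}{{\sf defect}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
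\newtheorem{definition}[thm]{Definition}

\begin{document}
\maketitle

\begin{abstract}
We show that, unless P${}={}$NP, no algorithm can decide whether a given Boolean predicate is approximation resistant. From a Turing machine $M$ we construct a predicate $P_M$. If $M$ runs forever, then beating the random assignment for $P_M$ is NP-hard, even on satisfiable instances. If $M$ halts, then the basic semidefinite program beats the random assignment, even on nearly satisfiable instances. Consequently, the characterization of [Khot, Tulsiani and Worah, STOC 2014] cannot be replaced by a decidable one. Over large alphabets we prove undecidability for every fixed arity $k\geq 4$.

Our hardness proof starts from Label Cover and does not use Unique Games. Our main new ingredient is a way to write a system of linear equations between probability distributions into a predicate, so that the predicate is resistant exactly when the system has a solution.
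\end{abstract}

\section{Introduction}
One lesson of the PCP theorem~\cite{FGLSS,AS,ALMSS} and its refinements is that, for many constraint satisfaction problems (CSPs), the most naive algorithm is already the best one. This paper asks whether one can tell for which problems this happens. We work over the alphabet $G=\bits^m$, viewed as a group under coordinatewise multiplication; the Boolean case is $m=1$.

\begin{definition}
Let $P\colon G^k\to\{0,1\}$ be a predicate. An instance $\Psi$ of ${\sf CSP}(P)$ is a list of constraints $P(a_1z_1,\ldots,a_kz_k)=1$, where $z_1,\ldots,z_k$ are distinct variables and $a_1,\ldots,a_k\in G$ are constants. The largest fraction of constraints satisfied by an assignment is denoted $\val(\Psi)$.
\end{definition}

A random assignment satisfies a fraction $\rho(P)=\E_x P(x)$ of the constraints in expectation. We call $P$ \emph{approximation resistant} if for every $\eps>0$ it is NP-hard to distinguish $\val(\Psi)\geq1-\eps$ from $\val(\Psi)\leq\rho(P)+\eps$. We call $P$ \emph{$\eps$-approximable} if this task can be done in polynomial time, and \emph{approximable} if it is $\eps$-approximable for some $\eps>0$. Two stronger forms of resistance are also studied. For \emph{resistance on satisfiable instances} the YES case is $\val(\Psi)=1$. For \emph{strong resistance} the NO case is that every assignment has value within $\eps$ of $\rho(P)$. The first examples are due to H\r{a}stad.

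\begin{thm}[\cite{Hastad}]
Parity of three bits is approximation resistant. The OR of three bits is approximation resistant on satisfiable instances.
\end{thm}

Resistant predicates with small $\rho(P)$ give PCPs with small soundness. This is how Chan~\cite{Chan} obtained soundness $O(k/R^{k-2})$ for $k$-CSPs with alphabet size $R$. Minzer and Zheng~\cite{MZ} improved the soundness to $1/R^{k-1-\eps}$ by other methods, so an elementary algorithm is nearly optimal for the class of all $k$-CSPs. Such results concern the hardest constraints of a given arity. The finer question, which goes back to~\cite{Hastad}, is to classify the individual predicates for which the random assignment is optimal.

Much is known. No nonconstant predicate of arity $2$ is resistant, over any alphabet~\cite{Hastad2CSP}. Boolean predicates of arity $3$ are classified~\cite{Hastad,Zwick}, as are most of arity $4$~\cite{Hast}. Under the Unique Games Conjecture~\cite{KhotUG}, Austrin and Mossel~\cite{AM} showed that every predicate supporting a balanced pairwise independent distribution is resistant. Under the same conjecture, Raghavendra~\cite{Rag} showed that the basic semidefinite program (SDP) is optimal for every CSP, and Raghavendra and Steurer~\cite{RS} showed how to compute its approximation ratio to any desired precision. A proof of the conjecture has recently been announced~\cite{UGT}.

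These results do not provide a test for resistance. Austrin and Khot~\cite{AK} gave a characterization for even predicates on $k$-partite instances. Khot, Tulsiani and Worah~\cite{KTW} characterized strong resistance of all Boolean predicates, by the existence of a certain ``vanishing'' probability measure on a polytope. That measure is an infinite object. To our knowledge it has remained open whether its existence, or resistance itself, is decidable; see~\cite{KTW,Pot} for discussion. For satisfiable instances, a classification is the goal of the program begun in~\cite{BKM}.

Our main result rules out a decidable classification for all of these notions at once.

\begin{thm}\label{thm:main}
There is an algorithm that, given a Turing machine $M$, outputs a Boolean predicate $P_M$ with the following properties, where $M$ is run on the empty input.
\begin{enumerate}
\item If $M$ halts, then $P_M$ is approximable.
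\item If $M$ does not halt within $T\geq1$ steps, then it is NP-hard to distinguish the following two cases for an instance $\Psi$ of ${\sf CSP}(P_M)$:
\begin{itemize}
\item YES case: $\val(\Psi)=1$.
\item NO case: every assignment has value within $2^{-T}$ of $\rho(P_M)$.
\end{itemize}
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} is unconditional. We need P${}\neq{}$NP only to know that an approximable predicate is not also resistant.

\begin{cor}
Unless P${}={}$NP, each of the following properties of a Boolean predicate is undecidable: approximation resistance, strong approximation resistance, and approximation resistance on satisfiable instances.
\end{cor}

This contrasts with exact satisfiability, where the boundary between tractable and NP-hard CSPs is decidable~\cite{Bulatov,Zhuk}. The closest earlier result that we know of is due to Larrauri~\cite{Larrauri}, who proved that it is undecidable whether certain linear and affine relaxations solve a given promise CSP. That result is about particular algorithms, whereas Theorem~\ref{thm:main} separates polynomial time from NP-hardness.

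The arity of $P_M$ grows with $M$. Undecidability persists in the regime of~\cite{MZ}, where the arity is fixed and the alphabet is large.

\begin{thm}\label{thm:four}
Fix $k\geq4$. Unless P${}={}$NP, it is undecidable whether a given predicate $P\colon G^k\to\{0,1\}$ is approximation resistant, where $G=\bits^m$ is part of the input. The same holds for strong resistance and for resistance on satisfiable instances.
\end{thm}

In view of~\cite{Hastad2CSP}, the only arity left open is $k=3$. Our predicates are built for the purpose, so our results do not preclude classifications of restricted families such as symmetric predicates.

\paragraph{Application to the advantage over random.}
When the random assignment can be beaten, one may ask by how much. No bound in terms of the arity can be computed.

\begin{cor}
Unless P${}={}$NP, for every computable function $f\colon\mathbb N\to\mathbb N_{>0}$ there is a Boolean predicate, of some arity $k$, that is approximable but not $1/f(k)$-approximable.
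\end{cor}
\begin{proof}
Suppose not. Given $M$, let $k$ be the arity of $P_M$ and take $T\geq1$ with $2^{-T}\leq1/f(k)$. By Theorem~\ref{thm:main}, if $M$ halts then it does so within $T$ steps. This decides the halting problem.
\end{proof}

\subsection{PCP Construction Overview}
We design the predicate together with a PCP and an algorithm for it. One system of equations determines which of the two succeeds.

\subsubsection{Outer PCP}
The outer PCP is Khot's smooth Label Cover~\cite{KhotSmooth}, and we compose it with long codes following H\r{a}stad~\cite{Hastad}. Its role is to make the answers of the two provers nearly independent in the NO case. To retain perfect completeness, we only use noise that stays inside the accepting set of the predicate.

\subsubsection{Inner PCP}
The predicate has distinguished input bits $x_1,\ldots,x_n$, and the degree one part of $P/\rho(P)$ is $\sum_i c_ix_i$. The verifier draws a vector of biases $b$ from a polytope $K$, and obtains $x_i$ by querying a long code at a string of bias $b_i$. The expected answer to such a query is $\psi(b_i)$, for some odd function $\psi$ chosen by the prover. We arrange that all higher degree terms are negligible, so the prover's advantage is proportional to $\E_b\sum_ic_i\psi(b_i)$. It vanishes for all $\psi$ if
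\begin{equation}\label{eq:balance}
\sum_{i=1}^n c_i\Law(b_i)=0,
\end{equation}
where $\Law$ denotes the distribution of a random variable. Cancellation of this kind is the first level of the criterion of~\cite{KTW}, and it also underlies Potechin's resistant threshold function~\cite{Pot}.

Conversely, if no random point of $K$ satisfies~\eqref{eq:balance}, then duality gives a function $\psi$ with positive advantage on all of $K$, and we use $\psi$ to round the SDP. The difficulty is that the biases of an SDP solution need not lie in $K$. We therefore design the degree two and degree four parts of $P$ so that Gaussian rounding gains whenever the biases leave $K$.

\subsubsection{Our Main Analytical Statement}
It remains to show that~\eqref{eq:balance}, a single linear equation between distributions on the real line, can express computation.

\begin{lemma}[Informal version of Lemma~\ref{lem:laws}]
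From a Turing machine $M$ one can compute a rational polytope $K$ and rational weights $c_i$, such that some random point $b\in K$ satisfies~\eqref{eq:balance} if and only if $M$ runs forever.
\end{lemma}

We store a tape in the digits of a real number, as is done for dynamical systems and neural networks~\cite{Moore,SS}. Those simulations use piecewise linear maps. Here all relations between numbers are linear, and the equations between distributions supply the nonlinearity.

\section{Preliminaries}

\subsection{Tables and Fourier Analysis}
A \emph{character} of a cube $\bits^I$ is a monomial $\chi_S(x)=\prod_{i\in S}x_i$. We write $\one$ for an all-ones vector.

A \emph{table} $g$ assigns to each $z\in G^N$ a distribution over $G$, and answers each query with a fresh sample $g(z)$. It is \emph{folded} if for all $a\in G$, multiplying every coordinate of $z$ by $a$ multiplies the answer by $a$. For a character $\chi$ of $G$ let $g_\chi(z)=\E\chi(g(z))\in[-1,1]$. The Fourier coefficients of $g_\chi$ are indexed by sets $S\subseteq[N]\times[m]$. If $g$ is folded and $\widehat{g_\chi}(S)\neq0$, then every bit occurring in $\chi$ appears in an odd number of the pairs in $S$.

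A function $\Xi$ on a product probability space has an Efron--Stein decomposition $\Xi=\sum_J\Xi_J$; see~\cite{OD}. Set $\Inf_j^{\leq D}(\Xi)=\sum_{J\ni j,\,|J|\leq D}\|\Xi_J\|_2^2$. If $|\Xi|\leq1$, then $\sum_j\Inf^{\leq D}_j(\Xi)\leq D$.

\subsection{The Basic SDP}
The basic SDP has a unit vector $v_{z,\chi}$ for each variable $z$ and character $\chi$ of $G$, with one common vector for the trivial character. For a literal $az$ put $v_{az,\chi}=\chi(a)v_{z,\chi}$. Each constraint has a \emph{local distribution} $\nu$ on the values $(x_1,\ldots,x_k)\in G^k$ of its literals. For all $i,j,\chi,\chi'$, the expectation $\E_\nu\chi(x_i)\chi'(x_j)$ must equal the inner product of the corresponding vectors. In particular, each variable has a well defined marginal distribution on $G$. The SDP minimizes the average over the constraints of
\[
\rej(\nu)=\Pr_{x\sim\nu}[P(x)=0].
\]
Its optimum is at most $1-\val(\Psi)$, and can be approximated to any constant precision in polynomial time.

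Our \emph{roundings} draw one standard Gaussian vector $\Gamma$. They then assign the variables independently, using only the marginal of $z$ and the numbers $\langle v_{z,\chi},\Gamma\rangle$ to assign $z$. They commute with multiplication by constants, so the probability of satisfying a constraint depends only on its local distribution. We write this probability as $\rho(P)(1+\gain(\nu))$. We also allow a random choice between roundings.

\begin{lemma}\label{lem:round}
Let $\dfc\geq0$ be a continuous function of $\nu$. Suppose that:
\begin{enumerate}
\item there are $c,C>0$ such that for all small $\lambda>0$ some rounding satisfies, for every $\nu$,
\[
\gain(\nu)\geq c\lambda^4\dfc(\nu)-C(\lambda^5+\rej(\nu));
\]
\item some rounding has a continuous gain that is positive whenever $\dfc(\nu)=0$.
\end{enumerate}
Then $P$ is approximable.
\end{lemma}
\begin{proof}
By compactness there are $\gamma,H>0$ such that the second rounding has gain at least $\gamma-H\dfc(\nu)$ for all $\nu$. Use it with probability $q=c\lambda^4/(2H)\leq1/2$, and use the first rounding otherwise. The resulting gain is at least
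\[
\frac{c\gamma}{2H}\lambda^4-C(\lambda^5+\rej(\nu)).
\]
Fix $\lambda$ small and average over the constraints. We get $\eta>0$ such that an SDP solution of cost at most $2\eta$ rounds to an assignment of expected value greater than $\rho(P)+\eta$. Approximating the SDP optimum therefore distinguishes $\val(\Psi)\geq1-\eta$ from $\val(\Psi)\leq\rho(P)+\eta$.
\end{proof}

\subsection{Two Auxiliary Facts}
\begin{fact}\label{fact:dual}
Let $\mathcal L$ be a linear space of continuous real functions on a compact metric space. Either some function in $\mathcal L$ is positive everywhere, or there is a Borel probability measure under which all functions in $\mathcal L$ have mean zero.
\end{fact}
\begin{proof}
If $\mathcal L$ misses the open cone of positive functions, then the Hahn--Banach theorem gives a nonzero positive functional vanishing on $\mathcal L$. Apply the Riesz representation theorem.
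\end{proof}

The next fact turns a nonnegative function into a predicate, at the price of extra input bits.

\begin{fact}\label{fact:dense}
Given a finite set $\mathcal D$ of nonnegative rationals, one can compute an integer $N'$, a rational $\rho>0$, and sets $W_d\subseteq\bits^{N'}$ of density $\rho d$ for $d\in\mathcal D$, such that if $d>0$ then $W_d$ contains $\one$ and all its neighbors.
\end{fact}
\begin{proof}
Choose $\rho$ so that each $\rho d$ is a dyadic rational in $[0,1]$. For large $N'$, each nonzero $\rho d\,2^{N'}$ is an integer exceeding $N'$.
\end{proof}

\section{The PCP Construction}
In this section we describe one reduction that serves both Theorem~\ref{thm:main} and Theorem~\ref{thm:four}.

\subsection{The Outer PCP}
A Label Cover instance is a bipartite graph with a map $\pi_e\colon[L]\to[N]$ for each edge $e=(u,v)$. Left vertices $u$ receive labels in $[L]$ and right vertices $v$ receive labels in $[N]$. The edge $e$ is satisfied if $\pi_e$ maps the label of $u$ to the label of $v$. The instance is \emph{$\delta$-smooth} if for every $u$ and all distinct $a,a'\in[L]$, a random edge $e$ at $u$ has $\pi_e(a)=\pi_e(a')$ with probability at most $\delta$.

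\begin{thm}[\cite{AS,ALMSS,Raz,KhotSmooth}]\label{thm:lc}
For every $\delta>0$ there are $L$ and $N$ such that, given a $\delta$-smooth instance, it is NP-hard to distinguish the case that all edges can be satisfied from the case that at most a $\delta$ fraction can be.
\end{thm}

\subsection{The Inner PCP}
Our predicates have \emph{main arguments} $\bx=(x_1,\ldots,x_{k_0})\in G^{k_0}$. The remaining arguments are partitioned into \emph{bundles} of even size, and $P$ depends on a bundle only through the product of its members. We list all bits of these products as $\ell\in\bits^I$, and write $P(\bx,\ell)$. Let $\overline P(\bx)=\E_\ell P(\bx,\ell)$.

\begin{definition}\label{def:test}
A \emph{test} for $P$ consists of a map $r\colon G^{k_0}\to\bits^I$ and a finitely supported distribution $\Lambda$ over distributions $\nu$ on $G^{k_0}$, with all probabilities rational. Each $\nu\in\supp\Lambda$ must satisfy the following.
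\begin{enumerate}
\item[(T1)] $P(\bx,r(\bx))=1$ for all $\bx\in\supp\nu$.
\item[(T2)] For each $i\in I$ there are $\bx\in\supp\nu$ and $\ell,\ell'$ differing exactly in bit $i$, with $P(\bx,\ell)=P(\bx,\ell')=1$.
\item[(T3)] Every monomial in the Fourier expansion of $P(\bx,\ell)$ that involves $\ell$ contains a \emph{free} bit. A bit of $\ell$ is free if flipping it preserves the law of $r(\bx)$ for $\bx\sim\nu$. A bit of $\bx$ is free if flipping it preserves the joint law of those main arguments that occur in the monomial.
\end{enumerate}
The \emph{error} of the test is the supremum, over all $N$ and all folded tables $g$ on $G^N$, of
\[
\Big|\E_{\nu\sim\Lambda}\ \E_{X\sim\nu^{\otimes N}}\overline P\big(g(X_1),\ldots,g(X_{k_0})\big)-\rho(P)\Big|.
\]
Here $X$ is a matrix with independent columns $X^1,\ldots,X^N\sim\nu$ and rows $X_1,\ldots,X_{k_0}\in G^N$.
\end{definition}

\begin{lemma}\label{lem:pcp}
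Suppose that $P$ has a test of error at most $\beta$, and let $\eps>0$. Then it is NP-hard to distinguish satisfiable instances of ${\sf CSP}(P)$ from instances in which every assignment has value within $\beta+\eps$ of $\rho(P)$.
\end{lemma}

\subsection{The Composed PCP}\label{sec:composed}
Fix a small rational $\gamma>0$ and an instance from Theorem~\ref{thm:lc}. The proof contains a folded table $g_u$ on $G^L$ for each left vertex and a folded table $g_v$ on $G^N$ for each right vertex. Folding is enforced by keeping one variable for each orbit of strings under multiplication by constants, so that every query is a literal. A constraint is sampled as follows.
\begin{enumerate}
\item Choose an edge $e=(u,v)$, write $\pi=\pi_e$, and draw $\nu\sim\Lambda$ and $X\sim\nu^{\otimes N}$.
\item For each $a\in[L]$ independently, choose $\ell^a\in\bits^I$. With probability $1-\gamma$ let $\ell^a=r(X^{\pi(a)})$. Otherwise choose it uniformly from $\{\ell: P(X^{\pi(a)},\ell)=1\}$, which is nonempty by (T1).
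\item The vectors $\ell^1,\ldots,\ell^L$ specify a string in $G^L$ for each bundle. Give the members of the bundle uniformly random strings whose product is this string.
\item Query $g_v$ at the rows of $X$, query $g_u$ at the strings of step 3, and apply $P$ to the answers.
\end{enumerate}

To make the $k$ variables of a constraint distinct, replace each variable by $H$ copies, and let the $k$ queries use uniformly random distinct indices in $[H]$. Up to an error of $k^2/H$, the queries then behave as independent samples from tables in the sense of Section~2.1. We take $H$ so large that this error is below $\eps/2$. The probabilities of the outcomes for a given edge are rationals with bounded denominators, so we obtain a list of constraints in polynomial time.

\section{Linear Equations between Distributions}
The following lemma is the source of undecidability in the Boolean case.

\begin{lemma}\label{lem:laws}
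Given a Turing machine $M$, one can compute affine forms $A_1,\ldots,A_q$ on $\mathbb R^n$ with integer coefficients, and rationals $c_1,\ldots,c_n$ with $\sum_i|c_i|\leq1/4$, such that the polytope
\[
K=\{b\in[-1,1]^n : A_1(b)=\cdots=A_q(b)=0\}
\]
has the following properties.
\begin{enumerate}
\item If $M$ halts, there is an odd polynomial $\psi$ such that $\sum_ic_i\psi(b_i)>0$ for all $b\in K$.
\item If $M$ does not halt within $T\geq1$ steps, there is a random point $b\in K$, taking finitely many rational values with rational probabilities, such that $|\E\sum_ic_i\psi(b_i)|\leq2^{-T-1}$ for all $\psi\colon[-1,1]\to[-1,1]$.
\end{enumerate}
\end{lemma}

\subsection{The System}
We use the usual description of a computation by a local rule. The configuration of $M$ at time $t$ is a sequence $\omega^t=(\omega^t_1,\omega^t_2,\ldots)$ over an alphabet $\{0,\ldots,s-1\}$, with finitely many nonzero entries. Its first entry is always the end marker $1$, and we put $\omega_0^t=0$. The \emph{$i$th window} of $\omega^t$ is $(\omega^t_{i-1},\omega^t_i,\omega^t_{i+1})$, and a fixed rule $\Delta$ maps it to $\omega_i^{t+1}$. The machine halts when one of certain halting symbols appears. Let $\mathcal W$ be the set of triples $\tau=(\tau_1,\tau_2,\tau_3)$ with no halting symbol.

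Put $B=s^3+2$ and $[\omega]=\sum_{i\geq1}\omega_iB^{-i}$. We will use that a real number has at most one base $B$ expansion with digits in $\{0,\ldots,B-2\}$.

The unknowns are jointly distributed random variables with values in $[0,1]$. They are $Y$, $Y'$, and $U_\tau,V_\tau,V'_\tau,Z_\tau$ for each $\tau\in\mathcal W$. The intention is that $Y$ and $Y'$ encode consecutive configurations, and that the digits of $U_\tau$ mark the positions of the window $\tau$. We require the following linear equations to hold with probability one:
\begin{gather}
BV_\tau=Z_\tau+V'_\tau\quad(\tau\in\mathcal W),\label{eq:shift}\\
\sum_\tau U_\tau=\frac1{B-1},\label{eq:partition}\\
\sum_\tau\tau_1U_\tau=\frac YB,\qquad\sum_\tau\tau_2U_\tau=Y,\qquad\sum_\tau\tau_3U_\tau=BY-1,\qquad\sum_\tau\Delta(\tau)U_\tau=Y'.\label{eq:windows}
\end{gather}
Writing $\delta_a$ for the point mass at $a$, we also require
\begin{align}
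\Law(Z_\tau)+\Law(1-Z_\tau)&=\delta_0+\delta_1&&(\tau\in\mathcal W),\label{eq:digit}\\
2\Law(V_\tau)&=\Law(U_\tau)+\Law(V'_\tau)&&(\tau\in\mathcal W),\label{eq:cantor}\\
2\Law(Y)&=\delta_{[\omega^0]}+\Law(Y').\label{eq:run}
\end{align}

\begin{claim}\label{claim:nosol}
If the system \eqref{eq:shift}--\eqref{eq:run} has a solution, then $M$ does not halt.
\end{claim}
\begin{proof}
By~\eqref{eq:digit}, $Z_\tau\in\{0,1\}$ almost surely. Let $C_\tau\subseteq[0,1]$ be the closed support of $\Law(V_\tau)$. By~\eqref{eq:cantor}, both $U_\tau$ and $V'_\tau$ lie in $C_\tau$ almost surely. Then~\eqref{eq:shift} gives $C_\tau\subseteq(\{0,1\}+C_\tau)/B$. Iterating this inclusion shows that each point of $C_\tau$ has a base $B$ expansion with digits in $\{0,1\}$. Hence so does $U_\tau$, almost surely.

Since $|\mathcal W|\leq B-2$, we can compare digits in~\eqref{eq:partition}. For each $i\geq1$, exactly one $\tau\in\mathcal W$ is such that the $i$th digit of $U_\tau$ is $1$; call it $\tau^{(i)}$. On the event $Y=[\omega^t]$, comparing digits in the first three equations of~\eqref{eq:windows} shows that $\tau^{(i)}$ is the $i$th window of $\omega^t$. So if this event has positive probability, then $\omega^t$ has no halting symbol. Moreover, $Y'=[\omega^{t+1}]$ almost surely on this event, by the fourth equation. Now~\eqref{eq:run} gives $\Pr[Y=[\omega^t]]\geq2^{-t-1}$ for all $t$, by induction.
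\end{proof}

\begin{claim}\label{claim:sol}
If $M$ does not halt within $T$ steps, then there are random variables, with finitely many rational values and rational probabilities, that satisfy \eqref{eq:shift}--\eqref{eq:digit} exactly, and each equation in \eqref{eq:cantor} and \eqref{eq:run} up to an $\ell_1$ error of $2^{2-T}$.
\end{claim}
\begin{proof}
Let $t$ equal $j$ with probability $2^{-j-1}$ for $0\leq j<T-1$, and equal $T-1$ otherwise. Then
\begin{equation}\label{eq:geom}
\|2\Law(t)-\delta_0-\Law(t+1)\|_1=2^{2-T}.
\end{equation}
Put $Y=[\omega^t]$ and $Y'=[\omega^{t+1}]$. Let the $i$th digit of $U_\tau$ indicate whether the $i$th window of $\omega^t$ is $\tau$. These digits are eventually constant, so $U_\tau$ is rational. Let $t'$ be an independent copy of $t$. Obtain $V_\tau$ and $V'_\tau$ from $U_\tau$ by deleting the first $t'$ and $t'+1$ digits respectively, and let $Z_\tau$ be digit number $t'+1$. Equations \eqref{eq:shift}--\eqref{eq:digit} hold by construction. The error bounds follow from~\eqref{eq:geom}, applied to $t'$ for~\eqref{eq:cantor} and to $t$ for~\eqref{eq:run}.
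\end{proof}

\subsection{Proof of Lemma~\ref{lem:laws}}
We merge the $2|\mathcal W|+1$ equations \eqref{eq:digit}--\eqref{eq:run} into one by moving them to different parts of the line. Give each equation its own closed interval in $(0,1)$, with the intervals pairwise disjoint, and a rational affine bijection from $[0,1]$ onto that interval.

The vector $b$ has two kinds of coordinates. For each unknown $\xi$ there is a coordinate $2\xi-1$, with weight $c_i=0$. Next, move all terms of \eqref{eq:digit}--\eqref{eq:run} to the left. Each term is a multiple of $\Law(\xi)$, where $\xi$ is an affine, possibly constant, function of the unknowns. The term gets a coordinate equal to the image of $\xi$ under the bijection of its equation. Its weight is the coefficient of the term divided by $16(2|\mathcal W|+1)$, so that $\sum_i|c_i|=1/4$. The forms $A_1,\ldots,A_q$ express \eqref{eq:shift}--\eqref{eq:windows} and the definitions of the coordinates of the second kind.

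Since the intervals are disjoint, a random point of $K$ satisfies $\sum_ic_i\Law(b_i)=0$ exactly when it solves the system. Suppose that $M$ halts. Apply Fact~\ref{fact:dual} to the functions $b\mapsto\sum_ic_i\psi(b_i)$ on $K$, for continuous $\psi$. By Claim~\ref{claim:nosol}, one of them is positive. Only the values of $\psi$ on our intervals matter, so we may take $\psi$ odd, and then approximate it uniformly by an odd polynomial. This proves the first item. The second follows from Claim~\ref{claim:sol}, as the total error is at most $(|\mathcal W|+1)2^{2-T}/(16(2|\mathcal W|+1))\leq2^{-T-1}$.\qed

\section{Analysis of the PCP}
We now prove Lemma~\ref{lem:pcp} by analyzing the reduction of Section~\ref{sec:composed}.

\subsection{Completeness}
Given a labeling that satisfies all edges, let each table return the coordinate indexed by its label. If $u$ has label $a$, then the predicate is evaluated at $(X^{\pi(a)},\ell^a)$. Both cases of step 2 produce an accepted point, so all constraints are satisfied.

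\subsection{Soundness}
Suppose that no labeling satisfies more than a $\delta$ fraction of the edges, and fix the tables. Expand $P(\bx,\ell)$ into monomials. Those that do not involve $\ell$ sum to $\overline P$, and their contribution to the acceptance probability is within $\beta$ of $\rho(P)$. It remains to show that each other monomial contributes arbitrarily little. Fix one, and write it as
\[
\prod_{i=1}^{k_0}\chi_i(x_i)\prod_{\text{bundles }\mathcal B}\chi_{\mathcal B}(\ell_{\mathcal B}).
\]
The main arguments contribute $\Xi(X)=\prod_i(g_v)_{\chi_i}(X_i)$, which lies in $[-1,1]$.

\subsubsection{Averaging over the Bundles}
Averaging over step 3 convolves $|\mathcal B|$ copies of $(g_u)_{\chi_{\mathcal B}}$, which raises its Fourier coefficients to the even power $|\mathcal B|$. So the bundles together contribute
\[
\sum_{S=(S_a)_{a\in[L]}}w_u(S)\prod_{a\in[L]}\chi_{S_a}(\ell^a),\qquad S_a\subseteq I.
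\]
The weights $w_u(S)$ are nonnegative and depend only on $u$. By Parseval's identity their sum is at most $1$. By folding, if $w_u(S)>0$ then each bit of $\ell$ in our monomial belongs to some $S_a$.

Let $\overline S=\{a:S_a\neq\emptyset\}$, and let $\kappa_a(\bx)$ be the expectation of $\chi_{S_a}(\ell^a)$ given $X^{\pi(a)}=\bx$. The expectation of the monomial equals
\begin{equation}\label{eq:term}
\E_{e,\nu}\sum_Sw_u(S)\,\E_X\big[\Xi(X)\,\Theta_S(X)\big],\qquad\text{where}\quad\Theta_S(X)=\prod_{a\in\overline S}\kappa_a(X^{\pi(a)}).
\end{equation}
Fix an integer $D$. For each $S$ select $\min(D,|\overline S|)$ elements of $\overline S$. By smoothness, $\pi$ is injective on them except with probability at most $D^2\delta$. We assume below that it is, at a cost of $D^2\delta$ in~\eqref{eq:term}.

\subsubsection{Large Sets}
Suppose that $|\overline S|\geq D$. For $a\in\overline S$ pick $i\in S_a$, and take $\bx,\ell,\ell'$ from (T2). Given $X^{\pi(a)}=\bx$, each of $\ell$ and $\ell'$ is chosen with probability at least $\gamma2^{-|I|}$, and $\chi_{S_a}$ has opposite signs on them. Hence $\E|\kappa_a|\leq1-c_0\gamma$, where $c_0>0$ depends only on $P$ and the test. The $D$ selected factors of $\Theta_S$ are independent, so
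\[
|\E[\Xi\,\Theta_S]|\leq\E|\Theta_S|\leq(1-c_0\gamma)^D.
\]

\subsubsection{Small Sets}
Suppose that $|\overline S|<D$ and $w_u(S)>0$. We first show that $|\E\Xi\cdot\E\Theta_S|\leq\gamma$, using the free bit from (T3). If it is a bit of a main argument, flip it in all columns of $X$. This preserves the law of the rows on which $\Xi$ depends, and negates $\Xi$ by folding. So $\E\Xi=0$. If it is a bit of $\ell$, then it lies in some $S_a$. In that case $\E\chi_{S_a}(r(\bx))=0$, so $|\E\kappa_a|\leq\gamma$. All factors of $\Theta_S$ are independent, and therefore $|\E\Theta_S|\leq\gamma$.

Next, $\Theta_S$ is bounded by $1$ and depends only on the columns in $\pi(\overline S)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cov}
\big|\E[\Xi\,\Theta_S]-\E\Xi\cdot\E\Theta_S\big|^2\leq\sum_{\emptyset\neq J\subseteq\pi(\overline S)}\|\Xi_J\|_2^2\leq\sum_{a\in\overline S}\Inf^{\leq D}_{\pi(a)}(\Xi),
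\end{equation}
where the decomposition is taken with respect to $\nu^{\otimes N}$.

Consider the following random labeling. The vertex $u$ draws $S$ with probability $w_u(S)$ and takes a uniform element of $\overline S$. The vertex $v$ takes the label $j$ with probability $\E_\nu\Inf_j^{\leq D}(\Xi)/D$. Any remaining probability goes to an arbitrary label. This labeling satisfies at most a $\delta$ fraction of the edges, so
\[
\E_{e,\nu}\sum_{S:\,|\overline S|<D}w_u(S)\sum_{a\in\overline S}\Inf^{\leq D}_{\pi(a)}(\Xi)\leq D^2\delta.
\]
By~\eqref{eq:cov} and Cauchy--Schwarz, the small sets contribute at most $\gamma+D\sqrt\delta$ to~\eqref{eq:term}.

Altogether, \eqref{eq:term} is at most $\gamma+(1-c_0\gamma)^D+D^2\delta+D\sqrt\delta$ in absolute value. Choosing first $\gamma$, then $D$ and then $\delta$ makes this as small as we wish. This proves Lemma~\ref{lem:pcp}.\qed

\section{Proof of Theorem~\ref{thm:main}}

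\subsection{The Predicate}
Take $A_1,\ldots,A_q$, $K$ and $c_1,\ldots,c_n$ from Lemma~\ref{lem:laws}. After doubling the forms, there is an even integer $N_0>0$ such that on $\bits^n$ each $A_p$ takes even values in $[-N_0,N_0]$. Let $J$ be a disjoint union of sets $J_1,\ldots,J_q$ of size $N_0$. The arguments of the predicate are the following bits, where $N'$ is chosen below.
\begin{center}
\begin{tabular}{l|l|l}
main arguments & notation & bundles\\\hline
$x_1,\ldots,x_n$ & & none\\
$t_j,t_j'$ for $j\in J$ & $y_j=t_jt'_j$ & one of size $2$ for each $j$, with product $\tilde y_j$\\
$z_i,z_i'$ for $i\in[6]$ & $u_i=z_iz'_i$ & one of size $2$ for each $i$, with product $\tilde u_i$\\
$w_i$ for $i\in[N']$ & & one of size $4$ for each $i$, with product $\tilde w_i$
\end{tabular}
\end{center}
Thus $\ell=(\tilde y,\tilde u,\tilde w)$. Let $\mathcal F$ be the event that
\[
\tilde y=y\qquad\text{and}\qquad\sum_{j\in J_p}y_j=A_p(x)\quad\text{for all }p\in[q].
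\]
If a distribution is supported on $\mathcal F$ and makes every $y_j$ unbiased, then $\E x\in K$. With $\eps_0=1/(4|J|)$, define
\[
\phi=1+\sum_{i=1}^nc_ix_i+\eps_0\sum_{j\in J}y_j\tilde y_j,\qquad\qquad h=\sum_{i=1}^6(u_i-\tilde u_i).
\]
Note that $\phi\geq1/2$ and $\E\phi=1$.

We want accepted points outside $\mathcal F$ to have $h>0$, without $\mathcal F$ affecting the low degree terms of the predicate. Let $\zeta=\frac{55}{59}\delta_2+\frac2{59}\delta_{10}+\frac2{59}\delta_{12}$, and
\[
\zeta_0=\tfrac18\delta_0+\tfrac38\delta_4+\tfrac12\zeta,\qquad\qquad\zeta_1=\tfrac38\delta_2+\tfrac18\delta_6+\tfrac12\zeta.
\]
The distributions $\zeta_0$ and $\zeta_1$ have the same positive mean, say $12\alpha$, and both have second moment $12$. For $a\in\{0,1\}$, let $m_a(h)$ be the density of $\zeta_a$ with respect to the law of $h$ on uniform inputs. This is a symmetric function of the twelve bits $u_i,-\tilde u_i$. Its Fourier coefficients of degree one equal $\alpha$, and those of degree two equal $(\E_{\zeta_a}h^2-12)/132=0$. So
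\begin{equation}\label{eq:m}
m_a(h)=1+\alpha h+(\text{monomials in at least three of the }u_i,\tilde u_i).
\end{equation}

Let $d=\phi\cdot m_0(h)$ on $\mathcal F$ and $d=\phi\cdot m_1(h)$ outside $\mathcal F$. Apply Fact~\ref{fact:dense} to the values of $d$, obtaining $N'$, $\rho$ and the sets $W_d$. Define
\[
P_M=1\quad\Longleftrightarrow\quad(w_1\tilde w_1,\ldots,w_{N'}\tilde w_{N'})\in W_d.
\]

\begin{claim}\label{claim:pred}
The predicate $P=P_M$ has the following properties.
\begin{enumerate}
\item The average of $P$ over $u,\tilde u,w,\tilde w$ is $\rho\phi$. In particular, $\rho(P)=\rho$.
\item Every accepted point has $h\geq0$, and every accepted point with $h=0$ lies in $\mathcal F$.
\item As a polynomial in its arguments, $P/\rho$ has degree one part $\sum_ic_ix_i$, degree two part $\alpha h$, and degree four part $\eps_0\sum_jy_j\tilde y_j$.
\end{enumerate}
\end{claim}
\begin{proof}
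Averaging over $w$ gives $\rho d$, and $m_0,m_1$ have mean one, which proves the first item. The second follows from the supports of $\zeta_0$ and $\zeta_1$. For the third, each monomial of $P/\rho-d$ contains some $w_i\tilde w_i$, so it has degree at least five. By~\eqref{eq:m}, each monomial of $d-\phi\cdot(1+\alpha h)$ has degree at least six. It remains to expand $\phi\cdot(1+\alpha h)$.
\end{proof}

\subsection{Hardness}
Suppose that $M$ does not halt within $T$ steps. We construct a test with $r(\bx)=(y,u,w)$. To sample $\nu\sim\Lambda$, draw $b\in K$ as in the second item of Lemma~\ref{lem:laws}, and let $\nu$ be the following distribution.
\begin{itemize}
\item The bits $x_i$ are independent, with $\E x_i=b_i$.
\item Given $x$, the vector $y$ is uniform subject to $\sum_{j\in J_p}y_j=A_p(x)$ for all $p$. Given $y$, each pair $(t_j,t_j')$ is uniform subject to $t_jt'_j=y_j$.
\item The bits $z_i,z'_i,w_i$ are uniform and independent of everything else.
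\end{itemize}
For $j\in J_p$ we have $\E y_j=A_p(b)/N_0=0$ by symmetry. Hence $(t_j,t'_j)$ is uniform on $\bits^2$.

At $(\bx,r(\bx))$ the event $\mathcal F$ holds and $h=0$. So $d>0$ and $\one\in W_d$, which gives (T1). For (T2), take $\bx\in\supp\nu$ with $u=\one$, and let $\ell=(y,-\one,w)$. At $\ell$ and at each of its neighbors we have $h\in\{10,12\}$, so $d>0$, and $w\tilde w$ is $\one$ or a neighbor of $\one$. All these points are accepted. For (T3), the bits $z_i,z_i',w_i,\tilde u_i,\tilde w_i$ are free. By Claim~\ref{claim:pred}, a monomial that involves $\ell$ and none of these bits is some $t_jt'_j\tilde y_j$. In that monomial $t_j$ is free.

Finally, let $g$ be a folded table. Its answers for $z_i,z_i',w_i$ are uniform and independent of all other answers. Averaging $\overline P$ over them leaves $\rho(1+\sum_ic_ix_i)$. Let $\psi(a)$ be the expected answer of $g$ on a string of independent bits with mean $a$. Then
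\[
\Big|\E\overline P\big(g(X_1),\ldots,g(X_{k_0})\big)-\rho\Big|=\rho\,\Big|\E_b\sum_ic_i\psi(b_i)\Big|\leq2^{-T-1}.
\]
Lemma~\ref{lem:pcp} with $\eps=2^{-T-1}$ gives the second item of Theorem~\ref{thm:main}.

\subsection{The Algorithm}\label{sec:alg}
Suppose that $M$ halts. For a local distribution $\nu$ on all the arguments of $P$, define
\[
\off(\nu)=\Pr_\nu[P=0\text{ or }h>0],\qquad\qquad\dfc(\nu)=\off(\nu)+\sum_{j\in J}(\E_\nu y_j)^2.
\]
By Claim~\ref{claim:pred}, $\mathcal F$ fails with probability at most $\off(\nu)$. Since $h$ is an even integer in $[-12,12]$,
\begin{equation}\label{eq:h}
\E_\nu h\geq2\off(\nu)-14\rej(\nu).
\end{equation}
We check the two conditions of Lemma~\ref{lem:round}. Implicit constants depend only on $P$.

\paragraph{Gaussian rounding.}
We use the truncated linear rounding of Charikar and Wirth~\cite{CW}, which Austrin and H\r{a}stad~\cite{AH} also applied to quadratic polynomials that are positive on a predicate. Let $v_z$ be the vector of the variable $z$ for the nontrivial character. Assign to $z$ a random sign whose mean is $\lambda\langle v_z,\Gamma\rangle$, truncated to $[-1,1]$. By the Gaussian tail bound, ignoring the truncation changes the expectation of each monomial by $O(\lambda^5)$. Without truncation, monomials of odd degree have mean zero, and those of degree at least six contribute $O(\lambda^6)$. Claim~\ref{claim:pred} and Wick's formula give
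\[
\gain(\nu)=\alpha\lambda^2\E_\nu h+\eps_0\lambda^4\sum_{j\in J}Q_j+O(\lambda^5),
\]
where, if $s_j,s'_j$ are the members of the bundle with product $\tilde y_j$,
\[
Q_j=\E_\nu[t_jt_j']\,\E_\nu[s_js_j']+\E_\nu[t_js_j]\,\E_\nu[t_j's_j']+\E_\nu[t_js_j']\,\E_\nu[t_j's_j].
\]
On $\mathcal F$ we have $t_jt'_js_js'_j=1$. So in each of the three products, the two factors differ by at most $2\off(\nu)$. It follows that $Q_j\geq(\E_\nu y_j)^2-6\off(\nu)$. Together with~\eqref{eq:h}, this gives
\[
\gain(\nu)\geq\big(2\alpha\lambda^2-\tfrac32\lambda^4\big)\off(\nu)+\eps_0\lambda^4\sum_j(\E_\nu y_j)^2-O(\lambda^5+\rej(\nu)).
\]
For small $\lambda$, the first condition of Lemma~\ref{lem:round} follows with $c=\eps_0$.

\paragraph{Rounding the biases.}
Take $\psi$ from the first item of Lemma~\ref{lem:laws}, scaled so that $|\psi|\leq1$ on $[-1,1]$. If the marginal of a variable has mean $a$, assign to it a random sign with mean $\tau\psi(a)$. This respects negations because $\psi$ is odd. The gain is continuous, and
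\[
\gain(\nu)=\tau\sum_ic_i\psi(\E_\nu x_i)+O(\tau^2).
\]
If $\dfc(\nu)=0$, then $\nu$ is supported on $\mathcal F$ and every $y_j$ is unbiased, so $\E_\nu x\in K$. On the compact set $K$ the sum is bounded below by a positive constant. A small fixed $\tau>0$ therefore gives the second condition.

By Lemma~\ref{lem:round}, $P_M$ is approximable. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:four}}
It suffices to treat $k=4$, since we can add arguments that the predicate ignores. Over a large alphabet, the marginal of a single variable can hold the whole state distribution of a probabilistic automaton. This allows us to use only two main arguments.

A \emph{simple probabilistic automaton} has a finite state set $Q$, an initial state $s_0$, a set $Q_{\sf acc}$ of accepting states, and a transition rule $\Delta$. On reading the letter $\sigma$ in state $s$, it tosses a fair coin $c\in\bits$ and moves to $\Delta(s,\sigma,c)$. Let $p_\omega$ be the distribution of its state after reading the word $\omega$.

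\begin{thm}[\cite{Paz,GO}]\label{thm:pfa}
It is undecidable whether a given simple probabilistic automaton has a word $\omega$ with $p_\omega(Q_{\sf acc})>1/2$.
\end{thm}

We construct a predicate that is approximable if such a word exists. If there is none, the predicate will have tests of arbitrarily small error. Theorem~\ref{thm:four} then follows from Lemma~\ref{lem:pcp}.

\subsection{The Predicate}
By adding unreachable states and duplicating letters, assume that $Q$ is a Boolean cube, and that the letters are the elements other than $\one$ of a Boolean cube $\Sigma$. We use $\one\in\Sigma$ as a \emph{reset} letter. An element $x\in G$ consists of the fields
\[
x[f],\,x[c],\,x[u]\in\bits,\qquad x[\sigma]\in\Sigma,\qquad x[s]\in Q,\qquad x[y]\in Q\times\bits,\qquad x[w]\in\bits^{N'}.
\]
We view $\Sigma$ as a subgroup of $G$, and write $a\mu$ for the translate of a distribution $\mu$ by $a$. The predicate has main arguments $x_1,x_2$ and one bundle $\{x_3,x_4\}$, with product $\ell=x_3x_4$. Let $\mathcal F$ be the event that all of the following hold.
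\begin{itemize}
\item $x_1[f]=x_2[f]=1$, $x_2[\sigma]=\one$, and $\ell[y]=x_1[s,c]$.
\item If $x_1[\sigma]\neq\one$, then $x_2[s]=\Delta(x_1[s],x_1[\sigma],x_1[c])$.
\item If $x_1[\sigma]=\one$, then $x_2[s]=s_0$. If in addition $x_1[s]\in Q_{\sf acc}$, then $x_2[c]=1$.
\end{itemize}
Let $\mathcal X$ be the set of characters of $Q\times\bits$ that involve the last bit, and let $\eps_0=1/(4|\mathcal X|)$. Let $F_1(x)=x[f]/4$ if $x[\sigma,s,c]=\one$, and $F_1(x)=0$ otherwise. Put $F_2(x)=\E_{\sigma\in\Sigma}F_1(\sigma x)$, and define
\[
\phi=1+F_1(x_1)-F_2(x_2)+\eps_0\sum_{\chi\in\mathcal X}\chi(x_1[s,c])\,\chi(\ell[y]).
\]
Then $\phi\geq1/4$ and $\E\phi=1$. With $\bar u=x_1[u]x_2[u]$, let
\[
h=\bar u-\ell[u],\qquad m_0=1+\tfrac13h+\tfrac13\bar u\,\ell[u],\qquad m_1=1+h-\bar u\,\ell[u].
\]
Both $m_0$ and $m_1$ are nonnegative with mean one. The first is positive exactly when $h\geq0$, and the second exactly when $h=2$. Let $d=\phi m_0$ on $\mathcal F$ and $d=\phi m_1$ outside $\mathcal F$. Apply Fact~\ref{fact:dense} to the values of $d$, and let $P$ accept when $x_1[w]\ell[w]\in W_d$.

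As before, the average of $P$ over the $u$ and $w$ fields is $\rho\phi$. Accepted points have $h\geq0$, and those with $h=0$ lie in $\mathcal F$.

\subsection{Hardness}
Suppose that $p_\omega(Q_{\sf acc})\leq1/2$ for all words $\omega$. For $\sigma\in\Sigma$, let $\mu_{\omega,\sigma}$ be the distribution on $G$ with $x[f]=1$, $x[\sigma]=\sigma$ and $x[s]\sim p_\omega$, and with all other bits uniform and independent. Let $\omega'$ be the word $\omega\sigma$ if $\sigma\neq\one$, and the empty word otherwise.

Define $\nu_{\omega,\sigma}$ as follows. Draw $x_1\sim\mu_{\omega,\sigma}$, and set $x_2[f,\sigma,s]$ as $\mathcal F$ requires. If $\sigma=\one$, let $x_2[c]$ be an unbiased bit, generated from $x_1[s]$ and fresh randomness, that equals $1$ whenever $x_1[s]\in Q_{\sf acc}$. This is possible by our assumption. All other bits of $x_2$ are uniform and independent. In both cases the marginal of $x_2$ is $\mu_{\omega',\one}$.

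To sample from $\Lambda$, draw a uniform string in $\Sigma^T$ and let $\omega$ be its longest suffix without a reset letter. Then draw a uniform $\sigma\in\Sigma$, and output $\nu_{\omega,\sigma}$. The laws of $\omega$ and $\omega'$ have statistical distance at most $(1-1/|\Sigma|)^T$. Let $r(\bx)$ have $y$ field $x_1[s,c]$, $u$ field $\bar u$ and $w$ field $x_1[w]$, with all other bits equal to $1$.

Condition (T1) holds by construction. For (T2), take $\bx$ in the support with $\bar u=1$, and let $\ell$ be $r(\bx)$ with its $u$ bit flipped. Then $\ell$ and all its neighbors are accepted: one neighbor is $r(\bx)$, and at the other points $h=2$. For (T3), all bits in the $u$ and $w$ fields are free. The other monomials involving $\ell$ are $\chi(x_1[s,c])\chi(\ell[y])$ for $\chi\in\mathcal X$, and in these $x_1[c]$ is free.

Let $g$ be a folded table. Multiplying either row of $X$ by a constant supported on the $u$ and $w$ fields preserves the law of $X$. Hence these fields of the two answers are uniform and independent of the other fields, and
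\[
\E\overline P(g(X_1),g(X_2))=\rho\big(1+\E F_1(g(X_1))-\E F_2(g(X_2))\big).
\]
Let $\Phi(\omega)=\E F_2(g(Z))$ for $Z\sim\mu_{\omega,\one}^{\otimes N}$. Since $\mu_{\omega,\sigma}=\sigma\mu_{\omega,\one}$, folding and the definition of $F_2$ give $\E F_1(g(X_1))=\E\Phi(\omega)$. Also $\E F_2(g(X_2))=\E\Phi(\omega')$. As $|\Phi|\leq1/4$, the error of the test is at most $(1-1/|\Sigma|)^T$, which tends to zero as $T$ grows.

\subsection{The Algorithm}
Suppose that some word is accepted with probability greater than $1/2$. Define $\off(\nu)$ as in Section~\ref{sec:alg}, and let
\[
\dfc(\nu)=\off(\nu)+\sum_{\chi\in\mathcal X}b_\chi^2,\qquad\text{where }b_\chi=\E_\nu\chi(x_1[s,c]).
\]

\paragraph{Gaussian rounding.}
We choose uniformly between two roundings. In each, the bits that are not mentioned are uniform and independent.

The first gives the $u$ bit of each variable the mean $\lambda^{3/2}\langle v,\Gamma\rangle$, truncated to $[-1,1]$, where $v$ is the vector of that bit. The average of $P/\rho$ over all other fields is a convex combination of $m_0$ and $m_1$. So the gain is $\alpha\lambda^3\E_\nu h+O(\lambda^5)$ for a constant $\alpha\geq1/3$. Here $\E_\nu h\geq2\off(\nu)-4\rej(\nu)$.

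The second treats a variable with marginal $\mu$ as follows. It draws the fields $(s,c)$ with density $1+\lambda^2\sum_{\chi\in\mathcal X}\E_{x\sim\mu}[\chi(x[s,c])]\,\chi$. Independently, it draws the field $y$ with density $1+\sum_{\chi\in\mathcal X}\xi_\chi\,\chi$. Here $\xi_\chi$ is $\lambda\langle v_\chi,\Gamma\rangle$ truncated to absolute value at most $1/|\mathcal X|$, and $v_\chi$ is the vector of the character $x\mapsto\chi(x[y])$. The $f$, $u$ and $w$ fields are uniform, so only the last sum in $\phi$ contributes to the gain, which is
\[
\eps_0\lambda^4\sum_{\chi\in\mathcal X}b_\chi\,\E_\nu\chi(\ell[y])+O(\lambda^5)\ \geq\ \eps_0\lambda^4\sum_{\chi\in\mathcal X}\big(b_\chi^2-2\off(\nu)\big)-O(\lambda^5).
\]
The inequality uses that $\ell[y]=x_1[s,c]$ on $\mathcal F$. For small $\lambda$, the average of the two gains satisfies the first condition of Lemma~\ref{lem:round}.

\paragraph{Rounding the marginals.}
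For a distribution $\mu$ on $G$, let $\bar\mu$ be its marginal on the fields $(\sigma,s,c)$. Let $\mu_1,\mu_2$ be the marginals of $x_1,x_2$ under $\nu$.

\begin{claim}\label{claim:theta}
There is a polynomial $\theta$ such that $\theta(\bar\mu_1)>\E_{\sigma\in\Sigma}\theta(\sigma\bar\mu_2)$ whenever $\dfc(\nu)=0$.
\end{claim}
\begin{proof}
The distributions of defect zero form a compact set, so it suffices to find a continuous $\theta$. Suppose there is none. By Fact~\ref{fact:dual} there is a random $\nu$ of defect zero such that $\bar\mu_1$ has the same law as the translate of $\bar\mu_2$ by an independent uniform element of $\Sigma$.

Since $\nu$ is supported on $\mathcal F$, we have $\bar\mu_2=\delta_\one\otimes q'$ for a distribution $q'$ on $Q\times\bits$. Hence almost surely $\bar\mu_1=\delta_\sigma\otimes q$, where $\sigma$ is uniform and independent of $q$, and $q$ has the same law as $q'$. As all $b_\chi$ vanish, $q$ is the product of a distribution $p$ on $Q$ and an unbiased bit. Thus almost surely $q'$ is also the product of a distribution $p'$ and an unbiased bit, and $p,p'$ have the same law.

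We now use the definition of $\mathcal F$. If $\sigma=\one$, then $p'=\delta_{s_0}$. If $\sigma\neq\one$ and $p=p_\omega$, then $p'=p_{\omega\sigma}$. By induction on the length, $\Pr[p=p_\omega]\geq|\Sigma|^{-|\omega|-1}$ for every word $\omega$. So with positive probability both $p=p_\omega$ and $\sigma=\one$. In that case
\[
p_\omega(Q_{\sf acc})\leq\Pr_\nu[x_2[c]=1]=\tfrac12.
\]
This holds for every word, which contradicts our assumption.
\end{proof}

Let $\Theta(\mu)=\E_{x\sim\mu}[x[f]]\cdot\theta(\bar\mu)$, and fix $\tau>0$ with $\tau|\Theta|\leq1$. Assign to a variable with marginal $\mu$ the value $a\in G$ with probability $(1+\tau\Theta(a\mu))/|G|$. These probabilities sum to one because flipping the $f$ bit negates $\Theta$, and the rule commutes with multiplication by constants. The $y$, $u$ and $w$ fields of the output are uniform, so only $F_1$ and $F_2$ contribute to the gain. By their definitions,
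\[
\gain(\nu)=\frac{\tau}{8|\Sigma||Q|}\Big(\Theta(\mu_1)-\E_{\sigma\in\Sigma}\Theta(\sigma\mu_2)\Big).
\]
This is continuous in $\nu$. When $\dfc(\nu)=0$ we have $x_1[f]=x_2[f]=1$, and the gain is positive by Claim~\ref{claim:theta}. By Lemma~\ref{lem:round}, $P$ is approximable. Together with Theorem~\ref{thm:pfa}, this proves Theorem~\ref{thm:four}.\qed

\end{document}
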